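# Polynomial-size hitting sets for any-order read-once branching programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over fields of characteristic zero, we construct explicit hitting sets of size poly(n,d,w) for n-variate polynomials of individual degree at most d that have read-once oblivious algebraic branching programs of width w in every variable order. The best previous bound was poly(nd)·w^{O(log log w)}. This gives deterministic polynomial-time black-box identity testing for commutative read-once programs, low-rank tensors of unbounded order, diagonal depth-4 circuits, and sums of boundedly many products of sums of univariates. The proof works with spaces that are only approximately closed under restriction.

## 1. Introduction

Let 𝔽 be a field of characteristic zero. For f ∈ 𝔽[x₁,…,xₙ] and S ⊆ [n], let V_S(f) be the span of the polynomials obtained from f by substituting constants for the variables outside S. Its dimension is the rank of the coefficient matrix of f across the cut (S, Sᶜ). Equivalently, it is the least r for which

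$$f=\sum_{j=1}^r g_j(x_S)\,h_j(x_{S^c}).\tag{1}$$

In a shortest such expression, the g_j form a basis of V_S(f) and the h_j form a basis of V_{Sᶜ}(f).

The *width* of f is max_S dim V_S(f). Let 𝒞(n,d,w) be the class of n-variate polynomials of individual degree at most d and width at most w. By Nisan's theorem [Nis91], f has width at most w exactly when it has, in every variable order, a read-once oblivious algebraic branching program (ROABP) of width at most w. Such a program is a product of matrices of size at most w×w, one for each variable, whose entries are polynomials in that variable.

A *hitting set* for a class is a set of points on which no nonzero member vanishes identically. It is *explicit* if its points are rational and a deterministic algorithm lists them in time polynomial in the stated size bound.

### Previous results

The following bounds were known for 𝒞(n,d,w).

| Authors | Size |
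|---|---|
| Forbes–Shpilka [FS13] | (ndw)^{O(log n)} |
| Forbes–Saptharishi–Shpilka [FSS14] | d^{O(log w)}(nw)^{O(log log w)} |
| Gurjar–Korwar–Saxena [GKS17] | (ndw)^{O(log log w)} |
| Guo–Gurjar [GG20] | poly(nd)·w^{O(log log w)} |

The last bound is still the one used in the November 2026 paper [KST26].

In 2026, Bhardwaj, Lakhani, Mukhopadhyay, Saptharishi, Shastri and Sinhababu [BLM+26] gave polynomial-size hitting sets, in characteristic zero, for polynomials with a low-dimensional space of partial derivatives. This is a much smaller class: x₁⋯xₙ has width 1 but 2ⁿ independent derivatives. Their result for noncommutative branching programs evaluates at noncommuting matrices, so it does not supply scalar hitting sets.

### New results

**Theorem 1.** There is an explicit set of poly(n,d,w) points of ℚⁿ that is a hitting set for 𝒞(n,d,w) over every field of characteristic zero.

**Corollary 2.** In characteristic zero, the following classes have explicit hitting sets of size poly(n,d,w):

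- (a) commutative ROABPs of width w and individual degree d, including sums of w products of univariates;
- (b) diagonal depth-4 circuits ∑_{j≤w} c_j(∑_i g_{ij}(x_i))^{e_j} with e_j, deg g_{ij} ≤ d;
- (c) tensors of rank at most w in (𝔽^d)^{⊗n}, tested by pairing with rank-one tensors.

Problem (c) was studied by Forbes and Shpilka [FS12], who gave a quasipolynomial bound.

**Theorem 3.** Let n,k ≤ s and s ≥ 2. In characteristic zero there is an explicit hitting set of size s^{O(k)} for the n-variate polynomials T₁+⋯+T_k, where each T_i is a product of at most s sums of univariates of degree at most s.

The previous bound for these Σ^{[k]}ΠΣ∧ circuits was s^{O(k log log s)}, due to Dutta, Dwivedi and Saxena [DDS21].

**Corollary 4.** An ROABP of width at most w for f ∈ 𝒞(n,d,w) can be computed deterministically, with poly(n,d,w) field operations, from the values of f on an explicit set of poly(n,d,w) points independent of f.

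The exponents are large, and we do not optimize them. We make no claim about positive characteristic, or about programs that are narrow in only one order.

### Method

Kunis, Römer and von der Ohe [KRO20, Theorem 2.4 and Lemma 4.3] isolate the mechanism of Prony's method: a matrix of samples of f factors through evaluation maps, and the samples suffice once these maps have full rank. For exponential sums, a hyperbolic cross achieves full rank because the relations among the samples form an ideal.

We use a similar factorization, coming from (1). There is no ideal, but rank greater than r/2 on both sides already forces a nonzero sample. At a cut of *maximum* rank, an evaluation kernel of dimension at least r/2 would be approximately closed under restricting variables. We show that no such space vanishes on a suitable union of hyperbolic crosses.

The extremal argument in Lemma 8 adapts Petridis's proof of Plünnecke's inequality [Pet12]. The use of one long shared seed with many short seeds is inspired by Nisan and Zuckerman [NZ96].

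### Conventions

We work over ℂ. This loses nothing, since a finitely generated field of characteristic zero embeds in ℂ and our points are rational.

Two facts follow directly from (1). First, width is subadditive and submultiplicative. Second, suppose the variables are partitioned into blocks, and each variable in block j is replaced by a polynomial, possibly constant, in a single variable y_j. Then the width does not increase.

The *curve through* points p₀,…,p_{N−1} is the polynomial map γ of degree less than N with γ(j)=p_j. We identify ℤ_q with {0,…,q−1}. Expectations over finite sets are uniform.

## 2. Sampling subspaces

Let (N_ω) be a finite family of subspaces of a finite-dimensional complex space V. Call the family

- *δ-thin* if 𝔼 dim(U∩N_ω) ≤ δ dim U for every subspace U ⊆ V;
- *δ-balanced* if, for some Hermitian inner product on V, the orthogonal projections Π_ω onto N_ω satisfy 𝔼Π_ω ⪯ δI.

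The next lemma is a form of Brascamp–Lieb scaling, and its proof follows ideas in [BCCT08].

**Lemma 5.** A δ-thin family is δ′-balanced for every δ′>δ.

*Proof.* Assume δ′<1, and put α=1−δ and β=1−δ′. Identify V with ℂ^b. Choose matrices M_ω of full row rank with kernels N_ω. For Hermitian A ⪰ I, define

$$\Phi(A)=\mathbb E\log\det(M_\omega AM_\omega^*)-\beta\log\det A,$$

where an empty determinant is 1.

We first show that Φ attains its infimum. Take a minimizing sequence A_ν, with eigenvalues λ_{ν1} ≥ ⋯ ≥ λ_{νb} ≥ 1. Pass to a subsequence along which corresponding orthonormal eigenbases converge to a basis u₁,…,u_b.

Let J_ω be the set of j such that M_ωu_j is outside the span of M_ωu₁,…,M_ωu_{j−1}. By Cauchy–Binet, there is c>0 such that, for all ω and all large ν,

$$\det(M_\omega A_\nu M_\omega^*)\ge c\prod_{j\in J_\omega}\lambda_{\nu j}.$$

Thinness applied to span(u₁,…,u_t) gives 𝔼|J_ω∩[t]| ≥ αt. The numbers log λ_{νj} are nonnegative and nonincreasing in j, so summation by parts gives

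$$\Phi(A_\nu)\ge(\alpha-\beta)\log\det A_\nu+\log c.$$

Thus det A_ν is bounded. Since A_ν ⪰ I, the sequence is bounded, and a minimizer A exists.

The derivative of Φ at A is nonnegative in every direction vv\*. Therefore

$$\mathbb E\,A^{1/2}M_\omega^*(M_\omega AM_\omega^*)^{-1}M_\omega A^{1/2}\succeq\beta I.$$

The matrix being averaged is the orthogonal projection onto (A^{−1/2}N_ω)^⊥. The inner product ⟨A^{−1/2}u, A^{−1/2}v⟩ therefore has the required property. ∎

**Lemma 6.** Let q be prime and α>0, and let (N_c), c∈ℤ_q, be (1−α)-thin. If 8/α ≤ m ≤ q, then the family

$$N'_{\xi,\eta}=\bigcap_{y=1}^mN_{\xi+\eta y},\qquad(\xi,\eta)\in\mathbb Z_q^2,$$

is ¼-balanced.

*Proof.* By Lemma 5, choose an inner product for which A := 𝔼(I−Π_c) ⪰ (α/2)I. Put T=∑_{y=1}^m(I−Π_{ξ+ηy}), and let Q be the orthogonal projection onto the range of T. Then I−Q projects onto ker T=N′_{ξ,η}.

The points ξ+ηy are uniform and pairwise independent. Hence 𝔼T=mA and 𝔼T² ⪯ mA+m²A². With G=(mA)^{−1}, we have

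$$0\preceq(Q-TG)^*(Q-TG)=Q-TG-GT+GT^2G.$$

Taking expectations gives 𝔼Q ⪰ I−G ⪰ ¾I. ∎

We use the Margulis–Gabber–Galil theorem [GG81; HLW06, §8]. For every q, it gives an explicit undirected 8-regular multigraph on ℤ_q² whose walk operator has norm at most 5√2/8 on functions of mean zero. For λ ≤ ½, a power of this graph has that norm at most λ and has degree λ^{−O(1)}. Call this power G(q,λ). It has q²λ^{−O(L)} walks with L vertices.

The following is the usual hitting property of expander walks (see [HLW06]), adapted to subspaces.

**Lemma 7.** Let (N_ω), ω∈ℤ_q², be δ-balanced in V. For a uniformly random walk ω₁,…,ω_L in G(q,λ), with L ≥ 2,

$$\Pr\Big[\bigcap_{u=1}^LN_{\omega_u}\ne0\Big]\le(\delta+\lambda)^{L-1}\dim V.$$

*Proof.* Give End V the Hilbert–Schmidt inner product. The map P_ω(X)=Π_ωXΠ_ω is an orthogonal projection. Also 𝔼P_ω ⪯ δ, because ‖Π_ωXΠ_ω‖² ≤ tr(X\*Π_ωX). The quantity

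$$\langle I,P_{\omega_L}\cdots P_{\omega_1}I\rangle=\|\Pi_{\omega_L}\cdots\Pi_{\omega_1}\|_{HS}^2\tag{2}$$

is nonnegative, and is at least 1 if the intersection is nonzero.

On L²(ℤ_q²; End V), with the uniform probability measure, let P act pointwise by P_ω. Let W be the walk operator and J the averaging operator. Then ‖W−J‖ ≤ λ and ‖PJP‖=‖JPJ‖ ≤ δ, so ‖PWP‖ ≤ δ+λ.

The expectation of (2) is ⟨I,(PWP)^{L−1}I⟩, which is at most (δ+λ)^{L−1} dim V. Apply Markov's inequality. ∎

## 3. Few variables

Fix ℓ,d,w ≥ 1. All spaces in this section consist of polynomials in x₁,…,x_ℓ of individual degree at most d. Let R_{i,c} be the linear operator that substitutes x_i=c. Operators for different variables commute. For a space Z, put

$$D_iZ=\sum_{c\in\mathbb C}R_{i,c}Z,\qquad\rho_i(Z)=\max_c\dim R_{i,c}Z.$$

If Z≠0, then ρ_i(Z) ≥ 1. The matrix of R_{i,c} on Z has entries of degree at most d in c. Considering a largest nonzero minor shows that

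$$\dim R_{i,c}Z=\rho_i(Z)\quad\text{for all but at most }d\dim Z\text{ values of }c.\tag{3}$$

Set

$$t=\ell^2,\qquad\Delta=16\ell^3\lceil w^{1/t}\rceil,\qquad M=9^\ell\Delta^{\ell^2}w,\qquad L=1+\lceil\log_2(4\ell w)\rceil.$$

Then M ≤ w²(2ℓ)^{O(ℓ²)}. Let q be the least prime that is at least max(M,2dw).

The next lemma eliminates one variable. The number of sample values it requires will be proportional to the factor by which the dimension drops, so these costs telescope.

**Lemma 8.** Let j∈[ℓ] and K ≥ 1. Suppose that 1 ≤ a=dim Z ≤ w and that dim D_iZ ≤ Ka for all i ≥ j. Then there are spaces 0≠Z′⊆B⊆D_jZ such that, with a′=dim Z′:

1. Z′⊆R_{j,c}Z for some c, and dim D_iZ′ ≤ ΔKa′ for all i>j.
2. The annihilators in B\* of the spaces B∩R_{j,c}Z, for c∈ℤ_q, form a (1−a′/(8Ka))-thin family.

*Proof.* Write R_c=R_{j,c} and ρ=ρ_j. Each objective optimized below takes finitely many values, so the optimizers exist.

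*Step 1: make the rank of restriction robust.* Choose a nonzero Z₁⊆Z minimizing ρ(Z₁)/(dim Z₁)^t. Put a₁=dim Z₁ and r=ρ(Z₁). Comparison with Z gives (a/a₁)^t ≤ ρ(Z)/r ≤ w. Minimality and Bernoulli's inequality also give

$$Y\subseteq Z_1,\quad\dim Y\ge\Big(1-\frac1{2t}\Big)a_1\quad\Longrightarrow\quad\rho(Y)\ge r/2.\tag{4}$$

*Step 2: control the other variables.* Put K₁=2ℓtKa/a₁, so that K₁ ≤ ΔK/8. For each i>j, choose Y_i⊆Z₁ maximizing

$$K_1\dim Y_i-\dim D_iY_i.$$

Comparison with Z₁ gives K₁ dim Y_i ≥ K₁a₁−Ka. Thus Y_i has codimension at most a₁/(2ℓt) in Z₁.

For any c, put N=Y_i∩ker R_c. Commutativity gives D_i(R_cY_i)=R_c(D_iY_i) and R_c(D_iN)=0. Comparing Y_i with N, we obtain

$$\dim D_i(R_cY_i)\le\dim D_iY_i-\dim D_iN\le K_1(\dim Y_i-\dim N)\le K_1r.\tag{5}$$

Let Y=Z₁∩⋂_{i>j}Y_i. By (4), ρ(Y) ≥ r/2. By (3) and q ≥ 2dw,

$$\mathbb E_{c\in\mathbb Z_q}\dim R_cY\ge r/4.$$

*Step 3: choose a space that restrictions span efficiently.* Put α=r/(8Ka). Choose B⊆D_jZ maximizing

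$$\psi(B)=\mathbb E_{c\in\mathbb Z_q}\dim(B\cap R_cY)-\alpha\dim B.$$

We have ψ(B) ≥ ψ(D_jZ) ≥ r/4−αKa=r/8. Hence, for some c, the space Z′=B∩R_cY satisfies r/8 ≤ a′ ≤ r. By (5),

$$\dim D_iZ'\le K_1r\le8K_1a'\le\Delta Ka'\qquad(i>j).$$

This proves the first assertion.

For the second, put B_c=B∩R_cY. Let U⊆B\*, and let U^⊥⊆B be its annihilator. Then

$$\dim(U\cap B_c^\perp)=\dim U-\big(\dim B_c-\dim(B_c\cap U^\perp)\big).$$

Since ψ(B) ≥ ψ(U^⊥), the term in parentheses has expectation at least α dim U. So (B_c^⊥) is (1−α)-thin. Finally, α ≥ a′/(8Ka), and the annihilator of B∩R_cZ is contained in B_c^⊥. ∎

**The sample set.** Let Γ⊆ℤ^ℓ consist of all points

$$\big((\xi_{u_j}+\eta_{u_j}y_j)\bmod q\big)_{j=1}^{\ell},$$

where

- (ξ₁,η₁),…,(ξ_L,η_L) is a walk in G(q,¼);
- u₁,…,u_ℓ∈[L];
- y₁,…,y_ℓ are positive integers with y₁⋯y_ℓ ≤ M.

The last condition defines a hyperbolic cross. It has at most ∑_y(M/∏y_j)²=M²ζ(2)^ℓ points. Since L^ℓ ≤ ℓ!e^L,

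$$|\Gamma|\le q^2\,2^{O(L)}L^\ell M^2\,2^\ell\le(dw)^{O(1)}(2\ell)^{O(\ell^2)}.$$

**Proposition 9.** Suppose that 1 ≤ dim Z ≤ w and dim D_iZ ≤ 2 dim Z for all i. Then some member of Z is nonzero at some point of Γ.

*Proof.* Put Z₀=Z. For j=1,…,ℓ, apply Lemma 8 to Z_{j−1} with K=2Δ^{j−1}, obtaining 0≠Z_j⊆B_j. Write a_j=dim Z_j. These spaces are chosen before any walk is selected.

Each Z_j lies in a restriction of Z_{j−1}. Therefore a_j ≤ a_{j−1} and

$$\dim B_j\le\dim D_jZ_{j-1}\le\dim D_jZ_0\le2w.$$

Put

$$m_j=\lceil128\Delta^{j-1}a_{j-1}/a_j\rceil\le9\Delta^\ell a_{j-1}/a_j.$$

The product telescopes, so ∏m_j ≤ M ≤ q.

For a random walk in G(q,¼), define

$$S_j=\{(\xi_u+\eta_uy)\bmod q:\ u\in[L],\ y\in[m_j]\}.$$

Apply Lemma 6 with m=m_j to the family in Lemma 8(2), and then apply Lemma 7. With probability at least 1−2w·2^{−(L−1)} ≥ 1−1/(2ℓ), the annihilators indexed by S_j have zero intersection. In that event,

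$$Z_j\subseteq B_j\subseteq\sum_{c\in S_j}R_{j,c}Z_{j-1}.$$

By the union bound, one walk gives these inclusions for all j. Composing them yields

$$0\ne Z_\ell\subseteq\operatorname{span}\{g(p):g\in Z,\ p\in S_1\times\cdots\times S_\ell\}.$$

This grid lies in Γ because ∏m_j ≤ M. ∎

**Theorem 10.** The class 𝒞(ℓ,d,w) has an explicit hitting set of size (dw)^{O(1)}(2ℓ)^{O(ℓ²)}.

*Proof.* Take all points (u_S,v_{Sᶜ}) with u,v∈Γ and S⊆[ℓ].

Let f≠0 belong to the class, and choose S maximizing r=dim V_S(f). Let Z be the kernel of evaluation V_S(f)→ℂ^Γ. If i∈S, then D_iZ⊆V_{S∖{i}}(f). If i∉S, then D_iZ=Z. In both cases dim D_iZ ≤ r. Proposition 9 therefore forces dim Z<r/2.

The set Sᶜ is also a maximizer, so the same conclusion holds for it. By (1), the sample matrix has the factorization

$$\big(f(u_S,v_{S^c})\big)_{u,v\in\Gamma}=\big(g_j(u_S)\big)_{u,j}\cdot\big(h_j(v_{S^c})\big)_{j,v}.$$

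The inner dimension is r, and both factors have rank greater than r/2. By Sylvester's rank inequality, their product is nonzero. ∎

## 4. From few variables to many

### Polylogarithmically many variables

**Lemma 11.** Fix an integer c ≥ 1. For s ≥ 2 and n ≤ ⌈log₂s⌉^c, the class 𝒞(n,s,s) has an explicit hitting set of size s^{O_c(1)}.

*Proof.* Put ℓ=⌈⌈log₂s⌉^{1/3}⌉, so that (2ℓ)^{O(ℓ²)}=s^{O(1)}. We construct hitting sets H_j for 𝒞(ℓ^j,s,s). Theorem 10 gives H₁.

Given H_j, let γ be the curve through it. Split the variables of a nonzero f∈𝒞(ℓ^{j+1},s,s) into ℓ consecutive blocks of size ℓ^j. Starting at a point where f is nonzero, replace its blocks one at a time by points of H_j, keeping the value nonzero. This is possible because fixing the other blocks leaves a nonzero member of 𝒞(ℓ^j,s,s).

It follows that f(γ(y₁),…,γ(y_ℓ)) is a nonzero member of 𝒞(ℓ, ℓ^j s|H_j|, s). Apply γ coordinatewise to the hitting set of Theorem 10 for this class to obtain H_{j+1}.

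For j ≤ 3c, each step increases the size and bit length only polynomially. Since n ≤ ℓ^{3c}, projecting H_{3c} to n coordinates finishes the proof. ∎

### Shifting to small support

We now follow the shift-and-hash strategy of [ASS13, FSS14], using Lemma 7 to obtain polynomially many shifts. Put

$$s=\max(n,d,w,16),\qquad\Lambda=\lceil\log_2s\rceil,\qquad k=\Lambda^3.$$

There is an explicit family ℋ of O(n) maps [n]→[k²] such that every set of at most k elements is mapped injectively by some member [FKS84]. Indeed, take a prime n<p ≤ 2n and the maps i↦1+((ai mod p) mod k²), for 1 ≤ a<p. Each pair collides with probability at most 2/k².

**Lemma 12.** If U is a space of polynomials in k variables and 1 ≤ dim U ≤ s, then

$$\frac1k\sum_{i=1}^k\rho_i(U)\ge\Big(1-\frac{\ln s}{k}\Big)\dim U.$$

*Proof.* Fix a monomial order. Let X⊆ℕ^k be the set of leading exponents of U, so |X|=dim U. Let X_i be the projection of X that deletes coordinate i.

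Choose one polynomial in U with leading exponent above each point of X_i. After multiplication by arbitrary nonzero polynomials in x_i, these polynomials still have distinct leading monomials. They are thus independent over ℂ(x_i), so ρ_i(U) ≥ |X_i|.

The Loomis–Whitney inequality [LW49] states that ∏|X_i| ≥ |X|^{k−1}. By AM–GM, the average of the |X_i| is at least |X|^{1−1/k}, and hence at least |X|(1−(ln s)/k). ∎

For a given f and a k-element set S, call p∈ℂⁿ *good for S* if no nonzero g∈V_S(f) satisfies R_{i,p_i}g=0 for all i∈S.

**Lemma 13.** There is an explicit nonempty set 𝒫⊆ℤⁿ of size s^{O(1)} that contains a good point for every f∈𝒞(n,d,w) and every k-element set S.

*Proof.* In this proof, set q=ks² and L=1+⌈(Λ+2)/log₂Λ⌉. Since Λ ≥ 4, we have L ≤ Λ.

Choose h∈ℋ, a walk ω_u=(ξ_u,η_u) with L vertices in G(q,1/k), and distinct labels j₁,…,j_L∈[k²]. Define p_i=η_u if h(i)=j_u, and p_i=0 if h(i) is not among the labels. Let 𝒫 consist of all points obtained this way. Its size is at most |ℋ|q²k^{O(L)}=s^{O(1)}.

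Now fix f and S={i₀,…,i_{k−1}}. For ω=(ξ,η), put

$$i(\omega)=i_{\xi\bmod k},\qquad N_\omega=V_S(f)\cap\ker R_{i(\omega),\eta}.$$

For uniform ω, the index i(ω) is uniform in S and independent of η. By Lemma 12 and (3), this family is ((ln s+1)/k)-thin. Since ln s+1<Λ, Lemma 5 shows that it is Λ^{−2}-balanced. Lemma 7 gives

$$\Pr\Big[\bigcap_uN_{\omega_u}\ne0\Big]\le s(\Lambda^{-2}+\Lambda^{-3})^{L-1}\le s\Lambda^{-(L-1)}\le\tfrac14.$$

Each fibre of i(·) has density 1/k. For u<v, the spectral bound shows that ω_u and ω_v both lie in a given fibre with probability at most 2/k². Thus Pr[i(ω_u)=i(ω_v)] ≤ 2/k. Some pair of indices coincides with probability at most L²/k ≤ ¼.

Consequently, some walk has distinct indices and zero intersection. Choose h injective on S, and take j_u=h(i(ω_u)). The resulting point satisfies p_{i(ω_u)}=η_u for all u, so it is good for S. ∎

### Proof of Theorem 1

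Let π be the curve through 𝒫. Let β be the curve through the nd+1 points 0 and c·e_i, where c∈[d] and e_i is the i-th unit vector. Since k²=Λ⁶, Lemma 11 gives a hitting set H′ of size s^{O(1)} for 𝒞(k²,s⁴,s⁴). Define

$$H=\Big\{\big(\pi_i(\tau)+\beta_i(y_{h(i)})\big)_{i=1}^n:\ \tau\in\{0,\dots,nd|\mathcal P|\},\ h\in\mathcal H,\ y\in H'\Big\}.$$

This set has size s^{O(1)}. Its construction uses a constant number of interpolations and evaluations of curves of polynomial degree and bit length, so it is explicit.

Let 0≠f∈𝒞(n,d,w). Goodness of π(τ) for S means that a certain matrix with entries polynomial in τ is injective. By Lemma 13 this holds for some τ, and hence for all but finitely many τ. Choose τ₀ so that p=π(τ₀) is good for every k-element set S.

Choose z∈ℂⁿ with f(p+z)≠0 whose support T is as small as possible. We claim that |T|<k. Otherwise, take S⊆T with |S|=k, and substitute x_i=p_i+z_i in f for all i∉S. This gives a nonzero g∈V_S(f). Minimality of T forces R_{i,p_i}g=0 for every i∈S, contradicting goodness.

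Since the individual degree is at most d, we may replace z by a vector in {0,…,d}ⁿ, supported within T, for which f(p+z)≠0. The polynomial τ↦f(π(τ)+z) is then nonzero and has degree at most nd|𝒫|. Fix τ∈{0,…,nd|𝒫|} at which it is nonzero.

Choose h∈ℋ injective on T, and put

$$F(y)=f\big((\pi_i(\tau)+\beta_i(y_{h(i)}))_{i=1}^n\big).$$

For i∈T, choose y_{h(i)} with β(y_{h(i)})=z_ie_i. Choose every other y_j with β(y_j)=0. At this point F equals f(π(τ)+z), so F≠0.

The substitution respects the blocks h^{−1}(j), so F has width at most w. Its degree is at most (nd)² ≤ s⁴. Hence F is nonzero at a point of H′, and f is nonzero at a point of H. ∎

## 5. Applications

### Proof of Corollary 2

(a) Commuting matrix factors can be arranged in any order, so the width is at most w.

(b) Across any cut, a sum of univariates has the form A(x_S)+B(x_{Sᶜ}). Expanding in powers of A shows that a polynomial of degree e in such a sum has width at most e+1. The circuit therefore computes a member of 𝒞(n,d²,w(d+1)).

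(c) Pair the tensor with ⊗_i(1,x_i,…,x_i^{d−1}). This gives a polynomial of width at most w whose coefficients are the entries of the tensor. ∎

### Proof of Theorem 3

We insert Theorem 1 into the Jacobian method of [ASSS16, DDS21]. Let f=∑T_i≠0, and discard zero terms.

Let κ be the generic rank of the Jacobian of T=(T₁,…,T_k). In characteristic zero, κ is the dimension of the irreducible variety X obtained as the Zariski closure of T(ℂⁿ). If κ=0, then f is constant and any point suffices. Otherwise, let J be a nonzero κ×κ minor, say in the rows T₁,…,T_κ. Its degree is at most D=ks².

*A point where no factor vanishes.* Each factor g of a T_i belongs to 𝒞(n,s,2). Along the curve γ through a hitting set for that class, the product of all factors is a nonzero polynomial of degree s^{O(1)}. Thus one of s^{O(1)} explicit points p=γ(τ) satisfies g(p)≠0 for every factor g.

*A point where J is nonzero.* The quotient J/(T₁⋯T_κ) is a determinant with entries ∑_g(∂_mg)/g, where g runs over the given factors of T_i. Shift by p, and replace each 1/g(p+x) by

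$$\sum_{e=0}^D(-1)^e\frac{(g(p+x)-g(p))^e}{g(p)^{e+1}}.$$

This expression has width at most D+1, and each ∂_mg is univariate. The resulting determinant Θ therefore has width at most κ!(s(D+1))^κ=s^{O(k)}, and it has degree s^{O(1)}.

Through degree D, the polynomial Θ agrees with the power series J(p+x)/∏_{i≤κ}T_i(p+x). So the lowest nonzero homogeneous component J₀ of J(p+x) is a scalar multiple of a homogeneous component of Θ. By interpolation, J₀ is a linear combination of deg Θ+1 dilates Θ(cx). It therefore has width s^{O(k)}.

Theorem 1 supplies s^{O(k)} vectors v, one of which has J₀(v)≠0. For that vector, J(p+zv)≠0 for some z∈{0,…,D}. We now have an explicit list of s^{O(k)} points containing a point p′ at which the Jacobian A has rank κ.

*Reduction to k variables.* Let B(θ) be the n×k matrix with entries θ^{mj}. As in [GR08], AB(θ) has rank κ for some θ∈{0,…,nk²}. To see this, row-reduce A so that the polynomials A_i(θ)=∑_m A_{im}θ^m, for i ≤ κ, are nonzero and have distinct degrees. By the rearrangement inequality, the expansion of det(A_i(θ^j))_{i,j≤κ} has a unique term of highest degree. That degree is at most nk².

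For this θ, the map y↦T(p′+B(θ)y) has differential of rank κ at 0, so its image is Zariski dense in X. The sum of the coordinates does not vanish identically on X, because f≠0. Thus f(p′+B(θ)y) is a nonzero polynomial of degree at most s², and it is nonzero somewhere on {0,…,s²}^k. Enumerating p′, θ and y gives s^{O(k)} points. ∎

### Proof of Corollary 4

We use the standard Hankel-matrix reconstruction (compare [BBB+00]). Let H be the set from Theorem 1. Query f at all points (u_{<i},c,v_{>i}) and (u_{≤i},v_{>i}), where u,v∈H, i∈[n] and c∈{0,…,d}. If all values vanish, then f=0.

Every g∈V_S(f) belongs to 𝒞(n,d,w), because V_T(g)⊆V_{T∩S}(f). Evaluation on H is therefore injective on each V_S(f). By (1), the matrix (f(u_{≤i},v_{>i}))_{u,v∈H} has rank r_i=dim V_{[i]}(f) ≤ w.

For i<n, find an invertible r_i×r_i submatrix A_i. Let U_i and W_i be the lists of prefixes and suffixes indexing its rows and columns. Equation (1) gives

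$$f(x)=f(x_{\le i},W_i)\,A_i^{-1}\,f(U_i,x_{>i}).$$

Applying these identities successively yields

$$f=f(x_1,W_1)\,A_1^{-1}\,f(U_1,x_2,W_2)\,A_2^{-1}\cdots A_{n-1}^{-1}\,f(U_{n-1},x_n).$$

This is an ROABP of width at most w. Its univariate entries are obtained by interpolating the queried values. ∎
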